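\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\x}{\mathfrak{x}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The complex Benjamin--Ono equation]{Sharp local well-posedness of the complex-valued Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Benjamin--Ono equation is shown to be locally well-posed for complex-valued data of any size in $B^{-1/2}_{2,1}(\R)\cap H^{-1/2,\sqrt{\log}}(\R)$, and in every $H^\sigma(\R)$ with $\sigma>-1/2$, provided that the imaginary part has a bounded primitive. Examples show that both hypotheses are sharp. Data of size $\epsilon$ in the spaces $\tH^\sigma$ of Ionescu and Kenig have lifespan at least $e^{c/\epsilon}$, and some of them blow up by time $e^{C/\epsilon}$.
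\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Our subject is the initial-value problem
\begin{equation}\label{BO}
\begin{cases}
\partial_tu+\mathcal{H}\partial_x^2u+\partial_x(u^2/2)=0;\\
u(0)=\phi,
\end{cases}
\end{equation}
on the real line, with $\mathcal H$ the Hilbert transform and $\phi$ {\it complex-valued}. For real data, global well-posedness is known in $H^1$ \cite{Ta}, in $L^2$ \cite{IoKe1}, and in $H^\sigma$ for all $\sigma>-1/2$ \cite{KLV}. For complex data the conservation laws are no longer coercive. Ionescu and Kenig \cite{IoKe2} introduced spaces $\tH^\sigma\subset H^\sigma$, $\sigma\geq0$, and constructed a Lipschitz flow on the time interval $[-1,1]$ for complex data which are small in $\tH^0$. We know of no later improvement of their theorem. Here we remove the smallness assumption, lower the regularity to the critical exponent $-1/2$, identify the correct condition on the low frequencies, and determine the lifespan of small solutions.

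We begin with the spaces. Let $D=-i\partial_x$. Fix a smooth even function $\eta$, nonincreasing on $[0,\infty)$, with $\eta=1$ on $[0,5/4]$ and $\eta=0$ on $[8/5,\infty)$. Let $P_{\leq k}=\eta(D/2^k)$, $P_{>k}=I-P_{\leq k}$, $P_0=P_{\leq0}$, and $P_k=P_{\leq k}-P_{\leq k-1}$ for $k\geq1$. For sequences $a=(a_k)_{k\geq0}$ and distributions $\phi$ let
\begin{equation}\label{Zdef}
\|a\|_\z=\sum_{k\geq0}|a_k|+\Big(\sum_{k\geq0}(k+1)|a_k|^2\Big)^{1/2},\qquad
\|\phi\|_Z=\big\|\big(2^{-k/2}\|P_k\phi\|_{L^2}\big)_{k}\big\|_\z .
\end{equation}
Thus $Z=B^{-1/2}_{2,1}\cap H^{-1/2,\sqrt{\log}}$, and $H^\sigma\hookrightarrow Z$ for every $\sigma>-1/2$. Elements of $Z$ have continuous primitives, so we may set
\[
[\phi]=\sup_{x,y\in\R}\Big|\int_x^y\phi\,\Big|\in[0,\infty].
\]
Our phase space is the real Banach space $\M$, and the flow will be holomorphic along its complex subspace $\B$:
\[
\M=\{\phi:\ \|\phi\|_Z+[\im\phi]<\infty\},\qquad \B=\{\phi:\ \|\phi\|_Z+[\phi]<\infty\}.
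\]
Finally, let $\dot Z=Z\cap\dot B^{-1/2}_{2,1}$ and, for $\sigma>-1/2$,
\[
\|\phi\|_{\tH^\sigma}=\|\phi\|_{H^\sigma}+\|P_0\phi\|_{L^1+\dot B^{-1/2}_{2,1}},\qquad
\|f\|_{\dot B^{-1/2}_{2,1}}=\sum_{k\in\mathbb Z}2^{-k/2}\|\widehat f\,\|_{L^2(2^{k-1}\leq|\xi|\leq2^k)}.
\]
For $\sigma\geq0$ these are the spaces of \cite{IoKe2}, with equivalent norms. Since $[f]\leq\|f\|_{L^1}$ and $[f]\leq\|\widehat f/\xi\|_{L^1}$, we have
\begin{equation}\label{emb}
\dot Z\hookrightarrow\B\hookrightarrow\M,\qquad \dot Z\cap H^\sigma\hookrightarrow\tH^\sigma\hookrightarrow\B\cap H^\sigma .
\end{equation}

A {\it smooth solution} on an interval $I$ is a function in $C(I:H^\infty)\cap C(I:\M)$ which satisfies the equation. A {\it solution} on an open interval $I$ is a function $u\in C(I:\M)$ such that every point of $I$ has a compact neighborhood $J$ on which $u$ is a limit in $C(J:\M)$ of smooth solutions. Some convention of this kind is needed below $L^2$, where $u^2$ has no direct meaning. The solutions constructed in \cite{IoKe2} and \cite{KLV} are solutions in this sense.

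\begin{theorem}\label{main}
Let $E=Z$ or $E=H^\sigma$, $\sigma>-1/2$.

(a) Every $\phi\in\M$ is the initial value of a unique maximal solution
\[
S(\phi)\in C((T_-(\phi),T_+(\phi)):\M)
\]
of \eqref{BO}. If $\phi\in\M\cap H^\sigma$, then $|T_\pm(\phi)|$ is bounded below in terms of $\sigma$, $\|\phi\|_{H^\sigma}$, and $[\im\phi]$. If $\phi\in\M\cap L^2$, the equation holds in the sense of distributions.

(b) Let $\phi\in\M\cap E$, and let $J\ni0$ be a compact subinterval of $(T_-(\phi),T_+(\phi))$. Then $S$ is a continuous map from a neighborhood of $\phi$ in $\M\cap E$ to $C(J:\M\cap E)$.

(c) With $\phi$ and $J$ as in (b), the map $h\mapsto S(\phi+h)-(\phi+h)$ is holomorphic from a neighborhood of $0$ in $\B\cap E$ to $C(J:\dot Z\cap E)$. In particular, by \eqref{emb}, the problem \eqref{BO} is locally well-posed for arbitrary data in $\tH^\sigma$, $\sigma>-1/2$, with a holomorphic flow.

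(d) If $\phi\in Z$ is real-valued, then $T_\pm(\phi)=\pm\infty$.
\end{theorem}

Our second theorem gives the lifespan of small solutions. Part (a), with $\sigma=0$, contains the main theorem of \cite{IoKe2}.

\begin{theorem}\label{life}
(a) For each $\sigma>-1/2$ there is $c>0$ such that, for $0<\epsilon\leq c$, all solutions with $\|\phi\|_{\tH^\sigma}\leq\epsilon$ exist on $J_\epsilon=[-e^{c/\epsilon},e^{c/\epsilon}]$. For every $\sigma'\geq\sigma$, the map $S$ is Lipschitz from $\tH^{\sigma'}$ to $C(J_\epsilon:\tH^{\sigma'})$ on those subsets of this ball which are bounded in $\tH^{\sigma'}$.

(b) There are a Schwartz function $\varphi$ and a constant $C$ such that, for every small $\epsilon>0$, some $\zeta\in\C$ with $|\zeta|\leq\epsilon$ satisfies $T_+(\zeta\varphi)\leq e^{C/\epsilon}$. The $L^2$ norm of this solution is unbounded as $t\to T_+$.
\end{theorem}

Both conditions in the definition of $\M$ are sharp. Proposition \ref{lattice} shows that $Z$ is the largest space, among those defined by a monotone norm of the sequence $(\|P_k\phi\|_{L^2})_k$, in which the complex flow is defined and bounded near the origin. Proposition \ref{mizo} shows that, for $\sigma>0$, the flow cannot be bounded in $H^\sigma$ near any $\phi$ with $[\im\phi]=\infty$.

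We comment on related work. The condition $[\im\phi]<\infty$ is the analogue of Mizohata's condition for linear Schr\"odinger equations \cite{Mi}. Conditions of this type appear for derivative nonlinear Schr\"odinger equations in \cite{Oz,Ak,KoOk}. Burq and Planchon \cite[Remark 1.1]{BuPl} suggested that their method should apply to complex data under an additional $\dot B^{-1/2}_{2,1}$ assumption. The direction $h$ in Theorem \ref{main} (c) has to be restricted, since even the real flow is not smooth on $H^\sigma$ \cite{MST,KoTz}. The space $H^{-1/2,\sqrt{\log}}$ was introduced by G\'erard and Topalov \cite{GeTo}, who proved well-posedness in it for real periodic data and asked about the line. Theorem \ref{main} (d) extends the result of \cite{KLV} on the line to the critical exponent. It does not settle the question in \cite{GeTo}, because we also assume $\phi\in B^{-1/2}_{2,1}$.

The proof does not use $X^{\sigma,b}$ spaces; the bilinear estimate of \cite{IoKe2} is false for $\sigma<0$, as is shown there. We start from G\'erard's explicit formula \cite{Ge}. For real data it expresses the solution through a unitary operator $\Omega_t(\phi)$ which intertwines the Lax operators at times $0$ and $t$. Our main estimate says that the analytic continuation of $\Omega_t(\phi)$ to complex $\phi$ is bounded on $L^2$ for short times. We prove it by expressing the kernel through the solution of a nonlocal first order equation in one variable. We solve this equation after a gauge transformation in the spirit of \cite{Ta}, and we bound the resulting oscillatory integral by the Carleson--Hunt theorem. Norms of the solution below $L^2$ are then recovered from the resolvent of the Lax operator applied to the solution itself, a device taken from Killip, Laurens, and Vi\c san \cite{KLV}.

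Section \ref{s2} collects the properties of our spaces. Section \ref{s3} contains the bound on $\Omega_t(\phi)$ and the bilinear estimate behind it. Theorems \ref{main} and \ref{life} (a) are proved in section \ref{s4}. Section \ref{s5} contains the proof of Theorem \ref{life} (b) and the two sharpness results.

\section{The normed spaces}\label{s2}

We write $\widehat f(\xi)=\int e^{-ix\xi}f(x)\,dx$ and $\|\cdot\|_p=\|\cdot\|_{L^p}$. Let $\x$ denote either $\z$ or one of the spaces $\ell^2_\delta$, $0<\delta<1/2$, with norm $\|(2^{\delta k}a_k)\|_{\ell^2}$. The left shift is a contraction on $\x$. The right shift by $n$ has norm at most $\sqrt{n+1}$ on $\z$ and $2^{\delta n}$ on $\ell^2_\delta$. Therefore the numbers
\[
c_k(f)=2^{-k/2}\|P_{\leq k}f\|_2,\qquad k\geq0,
\]
satisfy
\begin{equation}\label{equiv}
\|c(f)\|_\z\approx\|f\|_Z,\qquad \|c(f)\|_{\ell^2_\delta}\approx_\delta\|f\|_{H^{\delta-1/2}}.
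\end{equation}
By Bernstein's inequality,
\begin{equation}\label{highprim}
[f]\leq C\|f\|_Z\quad\text{if }\widehat f=0\text{ on }(-1,1).
\end{equation}

The dilations $\delta_\lambda\phi(x)=\lambda\phi(\lambda x)$ are automorphisms of all our spaces and preserve $[\,\cdot\,]$. If $n\geq0$ and $2^{n-1}<1/\lambda\leq2^n$, then $c_k(\delta_\lambda\phi)\leq\sqrt2\,c_{k+n}(\phi)$. Hence
\begin{equation}\label{scale}
\|\delta_\lambda\phi\|_Z\leq C\|\phi\|_Z\ \text{ for }\lambda\leq1,\qquad\lim_{\lambda\to0}\|\delta_\lambda\phi\|_Z=0.
\end{equation}
The limit is uniform on compact subsets of $Z$ and on bounded subsets of $H^\sigma$, $\sigma>-1/2$.

We need three auxiliary norms:
\begin{gather*}
\|g\|_A=\big\|\big(2^{k/2}\|P_kg\|_2\big)_k\big\|_\z,\qquad \|f\|_N=\|f\|_Z+\|P_0f\|_1,\\
\|G\|_Y=\|P_0G\|_\infty+\|P_0G'\|_1+\|P_{>0}G\|_A.
\end{gather*}
Note that $H^1\hookrightarrow A\hookrightarrow L^\infty$. For nonnegative sequences $c,h$ let
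\[
(c\star h)_j=\sum_{l\geq0}c_{\max(j,l)+4}\,h_l .
\]

\begin{lemma}\label{basic}
(a) With $C$ independent of $\x$,
\[
\|c\star h\|_\x\leq C\|c\|_\x\|h\|_\z,\qquad \sum_{j\geq0}\sum_{l\geq j}c_{l+4}h_l\leq\|c\|_\z\|h\|_\z .
\]

(b) Let $\widehat g$ be supported in $|\xi|\leq2^{l+2}$, $l\geq0$. Then
\begin{gather*}
c_j(fg)\leq C2^{l/2}\min(\|g\|_2,\|g\|_\infty)\,c_{\max(j,l)+4}(f),\\
\|P_0(fg)\|_1\leq C2^{l/2}\|g\|_2\,c_{l+4}(f).
\end{gather*}

(c) $\|fg\|_N\leq C\|f\|_Z\|g\|_A$.

(d) Multiplication by $\psi$ has norm at most $C\|\psi\|_{W^{2,\infty}}$ on $Z$ and on $A$.

(e) If $z\in\R$ and $G(x)=\int_z^xf$, then $\|G\|_Y\leq C\|f\|_N$.
\end{lemma}

\begin{proof}
(a) The terms with $l\leq j$ add up to at most $c_{j+4}\|h\|_{\ell^1}$. The remaining terms have norm at most $\sum_lc_{l+4}h_l\|\mathbf 1_{[0,l]}\|_\x$. We have $\|\mathbf 1_{[0,l]}\|_\z\leq2(l+1)$ and $\|\mathbf 1_{[0,l]}\|_{\ell^2_\delta}\leq\sqrt{l+1}\,2^{\delta l}$, so the Cauchy--Schwarz inequality gives the first bound. It also gives the second, whose left side is $\sum_l(l+1)c_{l+4}h_l$.

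(b) Let $n=\max(j,l)+4$. In $P_{\leq j}(fg)$ we may replace $f$ by $P_{\leq n}f$. Thus
\[
\|P_{\leq j}(fg)\|_2\leq2^{n/2}c_n(f)\|g\|_\infty,\qquad\|P_{\leq j}(fg)\|_1\leq C2^{n/2}c_n(f)\|g\|_2 .
\]
The first inequality gives the bound involving $\|g\|_\infty$, and the second gives the $L^1$ bound. For the bound on $c_j(fg)$ involving $\|g\|_2$, we combine Bernstein's inequality with the first inequality if $j\geq l$, and with the second if $j<l$.

Part (c) follows from (a) and (b), applied to $g=\sum P_lg$. Part (d) follows from the standard bound $\|P_j(\psi P_kf)\|_2\leq C2^{-2|j-k|}\|\psi\|_{W^{2,\infty}}\|P_kf\|_2$. For (e) we use $\|G\|_\infty\leq\|P_0f\|_1+[P_{>0}f]$, \eqref{highprim}, and $\|P_kG\|_2\leq C2^{-k}\|P_kf\|_2$ for $k\geq1$.
\end{proof}

We will also apply these norms to {\it families} $(f_z)_{z\in\R}$. In that case each Lebesgue norm in the definitions is replaced by its supremum over $z$, {\it before} the $\z$ norm is taken. The proof above bounds each dyadic piece by a positive combination of dyadic pieces, so Lemma \ref{basic} also holds for families.

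\section{Linear and bilinear estimates}\label{s3}

The substitution $u(t,x)=-2q(t,-x)$ turns \eqref{BO} into
\begin{equation}\label{q}
\partial_tq=\partial_x(|D|q-q^2).
\end{equation}
We use this form from now on, and write $\phi=q(0)$. The equation is invariant under $q\mapsto\overline q$, $q\mapsto q(-t,-x)$, and $q\mapsto\lambda q(\lambda^2t,\lambda x)$.

Let $\Pi=\mathbf 1_{(0,\infty)}(D)$, $L^2_+=\Pi L^2$, and $H^s_+=\Pi H^s$. We identify elements of $L^2_+$ with their holomorphic extensions to $\im z>0$. Let $T_bf=\Pi(bf)$ and $L_b=D-T_b$.

We recall the facts we need about {\it real} $\phi\in H^\infty$. There is a global solution $q\in C(\R:H^\infty)$ \cite{ABFS}. Let $V(t)$ be the unitary operators on $L^2_+$ defined by $V'=i(T_{|D|q}-T_q^2)V$, $V(0)=I$, and let
\[
\Omega_t=\Omega_t(\phi)=V(t)e^{itL_\phi^2}.
\]
By \cite[Sections 1.2 and 3]{Ge},
\begin{gather}
\Pi q(t)=\Omega_t\Pi\phi,\qquad L_{q(t)}\Omega_t=\Omega_tL_\phi,\label{lax}\\
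\Omega_tf(z)=\frac1{2\pi i}I_+\big[(\mathsf X-2tL_\phi-z)^{-1}f\big],\qquad f\in L^2_+,\ \im z>0.\label{explicit}
\end{gather}
Here $\mathsf X$ acts as $i\partial_\xi$ on Fourier transforms on $(0,\infty)$, $I_+f=\widehat f(0^+)$, and $-i(\mathsf X-2tL_\phi)$ is maximally dissipative. Formula \eqref{explicit} is stated in \cite{Ge} for $f=\Pi\phi$. The proof applies verbatim to any $f$, since all it uses about the vector $\Omega_tf$ is that $V(t)^*\Omega_tf=e^{itL_\phi^2}f$. If $f\in H^\infty_+$, then $g=\Omega_tf$ satisfies $\partial_tg=i(T_{|D|q}-T_q^2+L_q^2)g$, that is,
\begin{equation}\label{evol}
\partial_tg=iD^2g-2\partial_x\Pi(qg)+2(\partial_x\Pi q)\,g.
\end{equation}

For $\im z\geq0$ define
\begin{align*}
\widehat{\Res_zh}(\xi)&=i\,\mathbf 1_{\xi>0}\int_\xi^\infty e^{i(s^2-\xi^2)/2+iz(s-\xi)}\widehat h(s)\,ds,\\
\Ev_z(h)&=\frac1{2\pi}\int_0^\infty e^{is^2/2+izs}\widehat h(s)\,ds.
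\end{align*}
If $\im z>0$, then $\Res_z=(\mathsf X-D-z)^{-1}\Pi$ and $\Ev_z=(2\pi i)^{-1}I_+\Res_z$, and both are bounded on $L^2$. By \eqref{explicit}, for real $\phi$ and $\im z>0$ the function $\zeta\mapsto\Omega_{1/2}(\zeta\phi)f(z)$ is real-analytic on $\R$, and near $\zeta=0$
\begin{equation}\label{series}
\Omega_{1/2}(\zeta\phi)f(z)=\sum_{n\geq0}\zeta^n\Ev_z\big((-\phi\Res_z)^nf\big).
\end{equation}

For $R\geq1$ and $\epsilon>0$ let
\[
\U(R,\epsilon)=\{\phi\in\M:\ \|\phi\|_Z<\epsilon,\ [\im\phi]<R\}.
\]
This set is convex and invariant under conjugation. Let $\Sch$ be the Schwartz class. We call a map on $\U(R,\epsilon)\cap\Sch$ holomorphic if its restrictions to finite-dimensional subspaces of $\Sch$ are holomorphic. Such a map is determined by its values at real $\phi$, as one sees by considering $\re\phi+\zeta\im\phi$. Our main linear estimate is the following.

\begin{proposition}\label{omega}
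For every $R\geq1$ there are $\epsilon_0>0$ and $C_R$ with the following property. For $t\in[0,1/2]$, the family $\Omega_t(\phi)$ extends to all $\phi\in\U(R,\epsilon_0)\cap\Sch$, in such a way that $\phi\mapsto\Omega_t(\phi)f\in L^2_+$ is holomorphic for each $f\in L^2_+$ and
\begin{equation}\label{omegabound}
\|\Omega_t(\phi)f\|_2\leq C_R\|f\|_2 .
\end{equation}
\end{proposition}

The proof rests on a bilinear estimate. Let $U=e^{iD^2/2}$, which is convolution with $\gamma e^{-ix^2/2}$, $\gamma=e^{i\pi/4}/\sqrt{2\pi}$. Since $(e^{\pm i\xi^2/2}-1)/\xi$ is smooth and bounded,
\begin{equation}\label{U-1}
\|(U^{\pm1}-I)g\|_{H^1}\leq C\|g'\|_{H^1}
\end{equation}
for tempered distributions $g$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. For $z\in\R$ let
\[
\chi_z(x)=\chi(x-z),\qquad\Theta_z=U^{-1}\mathbf 1_{(z,\infty)}U .
\]

\begin{lemma}\label{bilinear}
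Assume that $f\in L^2$ and $H=H^\flat+H^\sharp$, where
\begin{equation}\label{Hnorm}
\|H^\flat\|_\infty+\|\partial_xH^\flat\|_{H^1}+\|H^\sharp\|_A\leq1 .
\end{equation}
Then
\[
\|f\cdot(\Theta_zH-\chi_zH^\flat)\|_N\leq C\|f\|_Z .
\]
The same holds for families indexed by $z$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bilinear}]
By \eqref{U-1}, $W:=UH=H^\flat+w$ with $\|w\|_A\leq C$. In particular $\|W\|_\infty\leq C$, and the numbers $h_k=2^{k/2}\|P_kW\|_2$, $k\geq1$, satisfy $\|h\|_\z\leq C$. With $\theta=\mathbf 1_{(z,\infty)}-\chi_z$,
\[
\Theta_zH-\chi_zH^\flat=(U^{-1}-I)(\chi_zH^\flat)+U^{-1}(\chi_zw)+U^{-1}(\theta W).
\]
The first two terms are bounded in $A$, by \eqref{U-1} and Lemma \ref{basic} (d). Lemma \ref{basic} (c) applies to them.

The function $\theta$ is a translate of a fixed compactly supported function of bounded variation. Thus
\[
\|P_{\leq l}\theta\|_\infty\leq C,\qquad\|P_l\theta\|_1\leq C2^{-l},\qquad\|P_l\theta\|_2\leq C2^{-l/2}.
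\]
We decompose $U^{-1}(\theta W)=b+\sum_{l\geq0}a_l$, where
\[
b=\sum_{k\geq1}U^{-1}(P_{\leq k-1}\theta\cdot P_kW),\qquad a_l=U^{-1}(P_l\theta\cdot P_{\leq l}W).
\]
We have $2^{j/2}\|P_jb\|_2\leq C\sum_{k\geq j-3}2^{(j-k)/2}h_k$. So $\|b\|_A\leq C$, and Lemma \ref{basic} (c) applies again.

The sum of the $a_l$ need not belong to $A$, and here we use dispersion. The function $\widehat{a_l}$ is supported in $|\xi|\leq2^{l+2}$. Since $U^{-1}$ is bounded on $L^2$ and from $L^1$ to $L^\infty$,
\[
\|a_l\|_2\leq C2^{-l/2},\qquad\|a_l\|_\infty\leq C2^{-l}.
\]
By Lemma \ref{basic} (b),
\[
\sum_lc_j(fa_l)\leq C\sum_l2^{-l/2}c_{\max(j,l)+4}(f),\qquad\sum_l\|P_0(fa_l)\|_1\leq C\sum_lc_{l+4}(f).
\]
The lemma follows from Lemma \ref{basic} (a) and \eqref{equiv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{omega}]
For real $\phi$ we have $\Omega_0=I$ and $\Omega_t(\phi)=\delta_\lambda^{-1}\Omega_{1/2}(\delta_\lambda\phi)\delta_\lambda$ with $\lambda=\sqrt{2t}$. By \eqref{scale} we may assume $t=1/2$. By density we may assume $f\in\Sch\cap L^2_+$. Let $\phi\in\U(R,\epsilon_0)\cap\Sch$, $\epsilon_0\leq1$.

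{\bf Step 1: the kernel.} For each $z\in\R$ we construct a solution $H_z$ of
\begin{equation}\label{ode}
\partial_xH_z=-i\phi\cdot\Theta_zH_z,\qquad(UH_z)(z)=1 .
\end{equation}
All norms in this step are norms of families. Let
\[
p=P_{\leq2}\phi,\qquad\Psi_z(x)=\exp\Big(i\int_z^x\chi_zp\Big).
\]
We have $\|p\|_{H^3}\leq C\epsilon_0$, and $[\im p]\leq R+C$ by \eqref{highprim}. Thus
\begin{equation}\label{Psi}
\|\Psi_z^{\pm1}\|_{W^{2,\infty}}\leq C_R,\qquad\|\partial_x\Psi_z^{\pm1}\|_{H^1}\leq C_R\epsilon_0 .
\end{equation}
We look for $H_z$ in the form $\Psi_z^{-1}G_z$ with $G\in Y$, and we set
\[
H_z^\flat=\Psi_z^{-1}P_0G_z,\qquad H_z^\sharp=\Psi_z^{-1}P_{>0}G_z .
\]
The left side of \eqref{Hnorm} is then at most $C_R\|G\|_Y$. The differential equation in \eqref{ode} is equivalent to $\partial_xG_z=\mathcal K_zG_z$, where
\[
\mathcal K_zG_z=-i\Psi_z\phi\cdot(\Theta_zH_z-\chi_zH_z^\flat)-iP_{>2}\phi\cdot\chi_zP_0G_z+i\chi_zp\cdot P_{>0}G_z .
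\]
We claim that
\begin{equation}\label{Kbound}
\|\mathcal KG\|_N\leq C_R\epsilon_0\|G\|_Y .
\end{equation}
For the first term this follows from Lemma \ref{bilinear} and Lemma \ref{basic} (d). For the third it follows from Lemma \ref{basic} (c) and (d). The $Z$ norm of the second term is controlled by Lemma \ref{basic} (d). By the Fourier supports,
\[
P_0\big(P_{>2}\phi\cdot\chi_zP_0G_z\big)=P_0\big(P_{>2}\phi\cdot P_{>0}(\chi_zP_0G_z)\big),
\]
and $\|P_{>0}(\chi_zP_0G_z)\|_{H^1}\leq C\|G\|_Y$. So the $L^1$ norm of this function is controlled by Lemma \ref{basic} (c). This proves \eqref{Kbound}.

Take $\epsilon_0$ small in terms of $R$. By \eqref{Kbound} and Lemma \ref{basic} (e), a Neumann series solves $G_z=1+\int_z^x\mathcal K_zG_z$, with $\|G-1\|_Y\leq C_R\epsilon_0$. Since $\Psi_z(z)=1$, the bounds \eqref{U-1} and \eqref{Psi} give $|(UH_z)(z)-1|\leq C_R\epsilon_0\leq1/2$. We divide $G_z$ and $H_z$ by $(UH_z)(z)$, and obtain a solution of \eqref{ode} with $\|G\|_Y\leq C$.

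For fixed $z$, the construction shows that $G_z\in Y$ depends continuously and holomorphically on $\phi\in\Sch$. So do the bounded continuous functions $H_z$ and $UH_z$. Changing $z$ amounts to translating $\phi$. Hence the function
\begin{equation}\label{kernel}
\Omega^\circ(\phi)f(z)=\gamma\int_\R e^{-i(x-z)^2/2}H_z(x)f(x)\,dx,\qquad z\in\R,
\end{equation}
is continuous in $z$ and holomorphic in $\phi$.

{\bf Step 2: the $L^2$ bound.} Let $F(x)=e^{-ix^2/2}f(x)$. We have to bound $\int e^{izx}H_zF\,dx$ in $L^2_z$. Let $h_k=\sup_z2^{k/2}\|P_kH_z^\sharp\|_2$, so that $\sum h_k\leq C_R$. By Plancherel's theorem,
\[
\Big|\int e^{izx}H_z^\sharp F\,dx\Big|\leq C\sum_{k\geq0}h_k\Big(2^{-k}\int_{|\xi+z|\leq2^{k+1}}|\widehat F(\xi)|^2\,d\xi\Big)^{1/2}.
\]
The right side has $L^2_z$ norm at most $C_R\|f\|_2$.

For the other part, let $\Phi(x)=\exp(-i\int_0^xp)$, so that $|\Phi^{\pm1}|\leq C_R$. We have $\Psi_z^{-1}=\Phi/\Phi(z)$ on $[z,\infty)$, and $\Psi_z$ is constant on $(-\infty,z-1]$. Thus $H_z^\flat=\Phi\beta_z+\widetilde\beta_z$, where
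\[
\beta_z=\mathbf 1_{(z,\infty)}\Phi(z)^{-1}P_0G_z,\qquad\widetilde\beta_z=\mathbf 1_{(-\infty,z]}\Psi_z^{-1}P_0G_z
\]
have supremum and total variation at most $C_R$. Integration by parts gives
\[
\Big|\int e^{izx}H_z^\flat F\,dx\Big|\leq C_R\big(\mathcal C(\Phi F)(z)+\mathcal CF(z)\big),\qquad\mathcal CF(z):=\sup_{a<b}\Big|\int_a^be^{izx}F\,dx\Big|.
\]
The Carleson--Hunt theorem states that $\|\mathcal CF\|_2\leq C\|F\|_2$ (\cite{Ca,Hu}; see \cite[Chapter 6]{Gr} for the line). Therefore $\|\Omega^\circ(\phi)f\|_2\leq C_R\|f\|_2$. By the theorems of Morera and Fubini, $\phi\mapsto\Omega^\circ(\phi)f$ is holomorphic with values in $L^2$.

{\bf Step 3: identification with $\Omega_{1/2}$.} Fix $z\in\R$, replace $\phi$ by $\zeta\phi$, and expand $H_z=\sum\zeta^nH^{(n)}$ near $\zeta=0$. Then $H^{(0)}=1$ and, for $n\geq1$,
\[
\partial_xH^{(n)}=-i\phi\,\Theta_zH^{(n-1)}\in L^2,\qquad(UH^{(n)})(z)=0 .
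\]
Let $e(x)=e^{-i(x-z)^2/2}$ and $h^\dagger=U^{-1}(eh)$. A direct computation gives
\begin{equation}\label{dagger}
h^\dagger(z+\xi)=\overline\gamma e^{i\xi^2/2+iz\xi}\widehat h(\xi),\qquad\text{hence}\qquad(\Res_zh)^\dagger(x)=i\,\mathbf 1_{x>z}\int_x^\infty h^\dagger .
\end{equation}
For $h\in\Sch$ let
\[
\Gamma_n(h)=\gamma\int_\R\Theta_zH^{(n)}\cdot eh\,dx=\gamma\int_z^\infty UH^{(n)}\cdot h^\dagger\,dx .
\]
By \eqref{dagger}, $\Gamma_0=\Ev_z$. The function $\widehat{\Res_zh}$ decays rapidly, so $\phi\Res_zh\in\Sch$. For $n\geq1$ we integrate by parts and obtain
\begin{align*}
\Gamma_n(h)&=-i\gamma\int_\R U\partial_xH^{(n)}\cdot(\Res_zh)^\dagger\,dx\\
&=-i\gamma\int_\R\partial_xH^{(n)}\cdot e\,\Res_zh\,dx=\Gamma_{n-1}(-\phi\Res_zh).
\end{align*}
Since $f\in L^2_+$, the function $f^\dagger$ is supported in $[z,\infty)$, and so $\Gamma_n(f)=\gamma\int H^{(n)}ef\,dx$. We conclude that the $n$th Taylor coefficient of $\Omega^\circ(\zeta\phi)f(z)$ is $\Ev_z((-\phi\Res_z)^nf)$.

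This expression is bounded and continuous on $\im z\geq0$ and holomorphic on $\im z>0$, because the exponentials in $\Res_z$ and $\Ev_z$ have modulus at most $1$. By Step 2 its boundary values are in $L^2$. It therefore belongs to $L^2_+$. By analytic continuation, $\Omega^\circ(\zeta\phi)f\in L^2_+$ for $\zeta\in[0,1]$. If $\phi$ is real and $\im z>0$, then $\Omega^\circ(\zeta\phi)f(z)$ and $\Omega_{1/2}(\zeta\phi)f(z)$ are real-analytic on $[0,1]$ and have the same Taylor series \eqref{series}. So $\Omega^\circ(\phi)=\Omega_{1/2}(\phi)$ for real $\phi$, and $\Omega^\circ$ is the required extension.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

We use two facts about holomorphic functions with values in a Banach space; see \cite{ArNi}. The first is Vitali's theorem: a locally bounded sequence which converges on a set with an accumulation point converges on the whole (connected) domain, to a holomorphic function. The second is that a locally bounded function is holomorphic if its compositions with a separating family of continuous linear functionals are holomorphic.

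We start with uniqueness. The operator $\partial_x$ is bounded from $H^1$ to $\dot Z$. So if $q\in C([0,T]:H^\infty)$ solves \eqref{q}, then
\begin{equation}\label{duh}
q(t)-q(0)=\partial_x\int_0^t(|D|q-q^2)\,dt'\in C([0,T]:\dot Z).
\end{equation}
In particular $q$ is a smooth solution as soon as $q(0)\in\M$.

\begin{lemma}\label{unique}
Let $q_1,q_2$ be smooth solutions on $[0,T]$, with $\|q_j(t)\|_{H^2}\leq K$ and $[\im q_j(0)]\leq K$. Then
\[
\|q_1(t)-q_2(t)\|_2\leq C(K,T)\|q_1(0)-q_2(0)\|_2 .
\]
\end{lemma}

\begin{proof}
Let $a=q_1+q_2$, $v=q_1-q_2$, and $w=\Pi v$. Then
\[
w_t=-iw_{xx}-aw_x-[\partial_x\Pi,a]v .
\]
The symbol of $\partial_x\Pi$ is Lipschitz, so the commutator has norm at most $C\|\widehat{a_x}\|_1\leq CK$ on $L^2$. Let $\rho=\exp(\int_0^x\im a)$. By \eqref{duh}, the functions $\rho^{\pm1}$, $\rho_t$, and $\rho_x$ are bounded in terms of $K$ and $T$. Since $i\rho_x-a\rho=-\rho\re a$,
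\[
\frac d{dt}\int\rho|w|^2=2\re\int(i\rho_x-a\rho)\overline ww_x+O(\|v\|_2^2)=\int(\rho\re a)_x|w|^2+O(\|v\|_2^2).
\]
The right side is $O(\|v\|_2^2)$. We add the same bound for the solutions $\overline{q_1},\overline{q_2}$ and apply Gronwall's inequality.
\end{proof}

Next we construct smooth solutions and bound them.

\begin{proposition}\label{apriori}
For every $R\geq1$ there is $\epsilon_1=\epsilon_1(R)>0$ such that each $\phi\in\U(R,\epsilon_1)\cap H^\infty$ is the initial value of a smooth solution $q$ on $[-1/2,1/2]$, and
\begin{align}
\|q(t)-\phi\|_{\dot Z}&\leq C_R\|\phi\|_Z,\label{a1}\\
\|q(t)\|_{H^\sigma}&\leq C_{R,\sigma}\|\phi\|_{H^\sigma},&&-1/2<\sigma\leq0,\label{a2}\\
\|q(t)\|_{H^n}&\leq C_{R,n}(1+\|\phi\|_2)^{2n}\|\phi\|_{H^n},&&n=1,2,\ldots.\label{a3}
\end{align}
Moreover, $q(t)\in L^2$ is holomorphic along the lines $\phi+\zeta h$, $h\in\B\cap H^\infty$.
\end{proposition}

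\begin{proof}
By symmetry we may take $t\geq0$. Until Step 5 we assume $\phi\in\Sch$.

{\bf Step 1: existence.} Using Proposition \ref{omega}, we define
\[
q(t)=\Omega_t(\phi)\Pi\phi+\overline{\Omega_t(\overline\phi)\Pi\overline\phi}.
\]
This function is holomorphic in $\phi$, satisfies \eqref{a2} with $\sigma=0$, and is the solution of \eqref{q} when $\phi$ is real. Replacing $\phi$ by $\overline\phi$ replaces $q$ by $\overline q$. By Vitali's theorem, applied on the line $\re\phi+\zeta\im\phi$, the maps $t\mapsto\Omega_t(\phi)f$ are continuous in $L^2$.

Let $f\in H^\infty_+$ and $g=\Omega_t(\phi)f$. We claim that \eqref{q}, \eqref{evol} (both integrated in time), and
\begin{equation}\label{boot}
Dg=\Omega_t(\phi)L_\phi f+\Pi(qg)
\end{equation}
hold for complex $\phi$. Indeed, they hold for real $\phi$, and all their terms are holomorphic in $\phi$ with values in $H^{-2}$. For the last term in \eqref{evol} this follows from
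\begin{equation}\label{plusplus}
\big|\big((\partial_x\Pi q)\,g\big)\widehat{\ }\,(\xi)\big|\leq\xi\,\|\widehat q\,\|_{L^2(0,\xi)}\|\widehat g\|_{L^2(0,\xi)},\qquad\xi>0.
\end{equation}

Suppose we know that $g\in C([0,1/2]:H^s)$ for all $f$ and $\phi$. Then the same is true of $q$, and \eqref{boot} improves the exponent $s$. We go from $0$ to $1/4$ because $L^1\hookrightarrow H^{-3/4}$, from $1/4$ to $1$ because $H^{1/4}\hookrightarrow L^4$, and from $n\geq1$ to $n+1$. Thus $q$ and $g$ belong to $C([0,1/2]:H^\infty)$, $q$ is a smooth solution, and \eqref{lax} holds on $H^\infty_+$.

For $v\in H^\infty$, the function $L_v^n\Pi v-D^n\Pi v$ is a sum of terms with $r+1$ factors $v$ and $n-r$ derivatives, $1\leq r\leq n$. We use Young's inequality on the Fourier side, the bound $\|\widehat v\|_1\leq C_n\|v\|_2^{1-1/(2n)}\|D^nv\|_2^{1/(2n)}$, and interpolation. This gives
\[
\|L_v^n\Pi v-D^n\Pi v\|_2\leq C_n\sum_{r=1}^n\|D^{n-r}v\|_2\|\widehat v\|_1^r\leq\tfrac14\|D^nv\|_2+C_n\|v\|_2^{2n+1}.
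\]
Now \eqref{a3} follows from \eqref{omegabound}, the identity $L_{q(t)}^n\Pi q(t)=\Omega_tL_\phi^n\Pi\phi$, and the same identity for $\overline q$.

{\bf Step 2: the resolvent.} Let $v\in H^\infty$, and let $c$ be a sequence with $c(v)\leq c$ and $\|c\|_\z\leq\epsilon_*$, where $\epsilon_*$ is a small absolute constant. Fix $k\geq0$. Suppose that $m\in H^1_+$ and $(L_v+2^k)m=\Pi F$. We write $m=\sum_{l\geq k}m_l$, where $m_k=P_{\leq k}m$ and $m_l=P_lm$ for $l>k$. Let $\mu_l=2^{l/2}\|m_l\|_2$ for $l\geq k$, and $\mu_l=0$ for $l<k$. Since $m=(D+2^k)^{-1}\Pi(F+vm)$, Lemma \ref{basic} (b) gives
\begin{equation}\label{mu}
\mu\leq C_*\big(c(F)+c\star\mu\big)
\end{equation}
with an absolute constant $C_*$. For small $\epsilon_*$, the positive operator $h\mapsto C_*\,c\star h$ has norm at most $1/2$ on $\z$. Taking $F=0$, we see that $L_v+2^k:H^1_+\to L^2_+$ is injective. It is a compact perturbation of $D+2^k$, so it is invertible.

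Let $d\in\z$ be the solution of $d=C_*(c+c\star d)$. It is nonnegative, it does not depend on $k$, and $\|d\|_\x\leq C\|c\|_\x$ by Lemma \ref{basic} (a). Let
\[
m=m(k,v):=(L_v+2^k)^{-1}\Pi v\in H^\infty_+ .
\]
Iterating \eqref{mu} gives $\mu\leq d$. Using Lemma \ref{basic} (b) and the identity
\begin{equation}\label{invert}
\Pi v=(D+2^k)m-\Pi(vm),
\end{equation}
we obtain
\begin{gather}
2^{k/2}\|m\|_2\leq\sum_{l\geq k}2^{(k-l)/2}d_l,\qquad c_k(\Pi v)\leq C2^{k/2}\|m\|_2+C(c\star d)_k,\label{m1}\\
\|P_0(vm)\|_1+\|P_0v\|_2\|P_0m\|_2\leq C\sum_{l\geq k}c_{l+4}d_l.\label{m2}
\end{gather}

{\bf Step 3: bounds in $Z$ and $H^\sigma$.} Let $c^\tau_k=\sup_{0\leq t\leq\tau}c_k(q(t))$. Since $q$ is continuous in $L^2$, the norms $\|c^\tau\|_\x$ are finite and continuous in $\tau$. Assume that $\|c^\tau\|_\z\leq\epsilon_*$, and let $d^\tau$ be the sequence associated with $c^\tau$ in Step 2. By \eqref{lax},
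\begin{equation}\label{transport}
m(k,q(t))=\Omega_t\,m(k,\phi),\qquad0\leq t\leq\tau .
\end{equation}
We combine \eqref{omegabound}, the first bound in \eqref{m1} at time $0$, and the second at time $t$. We do the same for $\overline q$. The result is
\[
c_k^\tau\leq C_R\sum_{l\geq k}2^{(k-l)/2}d_l^0+C(c^\tau\star d^\tau)_k .
\]
Hence $\|c^\tau\|_\x\leq C_R\|c^0\|_\x+C\epsilon_*\|c^\tau\|_\x$, with constants independent of $\x$. For small $\epsilon_*$ this gives
\begin{equation}\label{env}
\|c^\tau\|_\x\leq C_R\|c(\phi)\|_\x .
\end{equation}
If $\epsilon_1$ is small, a continuity argument with $\x=\z$ shows that the assumption $\|c^\tau\|_\z\leq\epsilon_*$ holds up to $\tau=1/2$. By \eqref{equiv} we obtain \eqref{a2} and $\|q(t)\|_Z\leq C_R\|\phi\|_Z$.

{\bf Step 4: low frequencies.} Let $\tau=1/2$ and $r_k=\sum_{l\geq k}c^\tau_{l+4}d^\tau_l$. By Lemma \ref{basic} (a) and \eqref{env}, $\sum r_k\leq C_R\|\phi\|_Z^2$. Let $0<\xi\leq2^{-k}$ and $m(t)=m(k,q(t))$. By \eqref{transport}, $m$ solves \eqref{evol}. So \eqref{plusplus} and \eqref{m2} give
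\[
|\widehat m(t,\xi)-e^{it\xi^2}\widehat m(0,\xi)|\leq C\xi r_k\leq C2^{-k}r_k .
\]
By \eqref{invert} and \eqref{m2}, $|\widehat q(t,\xi)-e^{it\xi^2}\widehat\phi(\xi)|\leq Cr_k$. Negative frequencies are treated by conjugation. Therefore
\[
\sum_{k\geq0}2^{k/2}\|\widehat q(t)-\widehat\phi\|_{L^2(|\xi|\leq2^{-k})}\leq C\sum_{k\geq0}r_k+C\|P_0\phi\|_2\leq C_R\|\phi\|_Z .
\]
Together with Step 3, this proves \eqref{a1}.

{\bf Step 5: data in $H^\infty$.} Let $\phi_n(x)=\eta(x/n)\phi(x)$. Then $\phi_n\in\Sch$ and $\phi_n\to\phi$ in $H^\infty$. Also $[\im\phi_n]\leq[\im\phi]$, because $\eta$ is an average of indicator functions of intervals. By \eqref{a3}, Lemma \ref{unique}, and interpolation, the corresponding solutions converge in $C([0,1/2]:H^\infty)$. The bounds pass to the limit. The cutoff is linear in $\phi$, so holomorphy passes to the limit as well.
\end{proof}

We now pass to rough data. Let $Q(\phi)=q-\phi$ and $\mathcal F_E=C([-1/2,1/2]:\dot Z\cap E)$.

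\begin{proposition}\label{local}
For every $R\geq1$ there is $\epsilon_2=\epsilon_2(R)>0$ such that, for every $E$ as in Theorem \ref{main}, $Q$ extends to a map $\U(R,\epsilon_2)\cap E\to\mathcal F_E$ which is continuous for the norm of $\M\cap E$. This map is holomorphic in the directions $\B\cap E$, and
\begin{equation}\label{lip}
\|Q(\phi)-Q(\phi')\|_{\mathcal F_E}\leq C\big(R,E,\|\phi\|_E+\|\phi'\|_E\big)\,\|\phi-\phi'\|_{\B\cap E}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\U_j=\U(jR,j\epsilon_2)$, with $\epsilon_2\leq\epsilon_1(6R)/6$. By \eqref{highprim} we may take $\epsilon_2$ so small that $P_{\leq n}\U_j\subset\U_{j+1}$ for all $n\geq0$ and $j\leq5$.

Suppose that $Q$ is bounded in $\mathcal F_E$ on the $E$-bounded subsets of $\U_{j+1}\cap H^\infty$. Then it is holomorphic with values in $\mathcal F_E$ along the lines in Proposition \ref{apriori}. Cauchy's estimate along the segment from $\phi$ to $\phi'$ gives \eqref{lip} on $\U_j\cap H^\infty$.

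By \eqref{a1} and \eqref{a2}, this proves \eqref{lip} on $\U_5\cap H^\infty$ for $E=Z$ and $E=H^\sigma$, $\sigma\leq0$. If $\sigma>0$, we fix an integer $n>\sigma$. For $\phi\in\U_4\cap H^\infty$ we compare $q$ with the solution with initial value $P_{\leq k}\phi$. Using \eqref{lip} with $E=L^2$, \eqref{highprim}, and \eqref{a3}, we get
\[
\|P_kq(t)\|_2\leq C(R,n,\|\phi\|_2)\big(\|P_{>k}\phi\|_2+2^{-nk}\|P_{\leq k}\phi\|_{H^n}\big).
\]
We multiply by $2^{\sigma k}$ and sum in $\ell^2$, to obtain $\|q(t)\|_{H^\sigma}\leq C(R,\sigma,\|\phi\|_2)\|\phi\|_{H^\sigma}$. So \eqref{lip} holds on $\U_3\cap H^\infty$ for every $E$.

By \eqref{lip} and \eqref{highprim}, the sequence $Q(P_{\leq n}\phi)$ converges in $\mathcal F_E$ for $\phi\in\U_1\cap E$, uniformly on compact sets. Its limit defines the extension, which inherits \eqref{lip} and holomorphy along lines. Being locally bounded, it is holomorphic in the directions $\B\cap E$. For fixed $n$, the map $\phi\mapsto Q(P_{\leq n}\phi)$ is continuous from $\U_1$ to $\mathcal F_E$, by Lemma \ref{unique}, \eqref{a3}, and \eqref{duh}. Hence the limit is continuous.
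\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be a compact subset of $\M$, or a bounded subset of $\M\cap H^\sigma$. Choose $R\geq1$ larger than $\sup_K[\im\phi]$. By \eqref{scale}, $\delta_\lambda K\subset\U(R,\epsilon_2(R))$ for some $\lambda>0$. After rescaling, Proposition \ref{local} provides a local flow for $|t|\leq\lambda^2/2$ on an open neighborhood of $K$ in $\M$. Neither the time nor the neighborhood depends on $E$. The trajectories of this flow are solutions. If $\phi\in L^2$, the smooth approximations converge in $L^2$, so the equation holds in the sense of distributions.

Consider any solution and any time $t_0$ in its interval. By Lemma \ref{unique}, its smooth approximations agree near $t_0$ with trajectories of the local flow. By continuity, so does the solution itself. Hence two solutions which agree at one time agree on their common interval, and there is a unique maximal solution. This proves (a).

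For (b) and (c) we take $K=S(\phi)(J)$. Near $\phi$, the map $S$ on $J$ is then a composition of finitely many local flows. Each of these has the asserted properties, by Proposition \ref{local} and the embedding $\dot Z\hookrightarrow\B$.

For (d) we may assume, by \eqref{scale}, that $\|\phi\|_Z$ is as small as we wish. For real Schwartz data, $\Omega_t$ is unitary for all $t$. So Step 3 in the proof of Proposition \ref{apriori} gives $\|q(t)\|_Z\leq C\|\phi\|_Z$ for all $t\in\R$, with an absolute constant. By density and (b), the solution with real initial value $\phi\in Z$ is real and obeys the same bound. It therefore stays in $\U(1,\epsilon_2(1))$, and is global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{life} (a)]
Let $\|\phi\|_{\tH^\sigma}\leq\epsilon$ and $\delta=\min(\sigma,0)+1/2>0$. By the definition of $\tH^\sigma$ and Bernstein's inequality, for $k,n\geq0$,
\[
c_k(\delta_{2^n}\phi)=2^{-(k-n)/2}\|\eta(D/2^{k-n})\phi\|_2\leq C\epsilon\min\big(1,2^{-\delta(k-n)}\big).
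\]
Hence $\|\delta_{2^n}\phi\|_Z\leq C_\sigma(n+1)\epsilon$, while $[\delta_{2^n}\phi]\leq C\epsilon$. So $\delta_{2^n}$ maps the ball into $\U(1,\epsilon_2(1))$ for some integer $n\approx_\sigma1/\epsilon$. Proposition \ref{local} gives solutions for $|t|\leq2^{2n-1}$. The Lipschitz bound follows from \eqref{lip} and \eqref{emb}.
\end{proof}

\section{Three examples}\label{s5}

Our first example is the blow-up of small solutions. The time scale $e^{C/\epsilon}$ reflects the exponentially small eigenvalue of the Lax operator of a small potential \cite{PeSu}. For real data it is the scale up to which Ifrim and Tataru \cite{IfTa} prove dispersive decay.

\begin{proof}[Proof of Theorem \ref{life} (b)]
Let $\varphi=\rho^2$, where $\rho\in\Sch$ is real and $\|\rho\|_2=1$. Define $\lambda$ and $\Lambda$ by $\Lambda=(2\pi)^{-1}\log\lambda=2/\epsilon$. Let $b(x)=\lambda^{1/2}\rho(\lambda x)$, so that $b^2=\delta_\lambda\varphi$. Assume, for contradiction, that $T_+(\zeta b^2)>1/2$ whenever $|\zeta|\leq\epsilon$.

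Let $F(\zeta)$ be the value of $\Pi S(\zeta b^2)(1/2)$ at $z=i$. By Theorem \ref{main} (c), $F$ is holomorphic for $|\zeta|<\epsilon$. By \eqref{lax} and \eqref{series}, near $\zeta=0$
\begin{equation}\label{Fzeta}
F(\zeta)=\zeta\,\Ev_i\big(b\,(I-\zeta\mathcal T)^{-1}b\big),\qquad\mathcal Tf:=-b\,\Res_i(bf).
\end{equation}

Let $\|f\|_2,\|g\|_2\leq1$. We can write $\widehat{bf}(\xi)=\alpha_f(\xi/\lambda)$, where $\|\alpha_f\|_{H^3}\leq C$ and $\alpha_f(0)=\langle f,b\rangle$. For $\xi>0$,
\[
\widehat{\Res_i(bf)}(\xi)=i\int_0^\infty e^{is\xi}e^{is^2/2-s}\alpha_f\big((\xi+s)/\lambda\big)\,ds .
\]
This is $O(1)$. For $\xi\geq1$, two integrations by parts show that it equals $-\alpha_f(\xi/\lambda)/\xi+O(\xi^{-2})$. Therefore
\[
\langle\mathcal Tf,g\rangle=\frac1{2\pi}\int_{1/\lambda}^\infty\alpha_f\overline{\alpha_g}\,\frac{d\xi}\xi+O(1)=\Lambda\langle f,b\rangle\langle b,g\rangle+O(1).
\]
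That is, $\mathcal T=\Lambda\langle\cdot,b\rangle b+\mathcal T_1$ with $\|\mathcal T_1\|\leq C$. Also
\[
\Ev_i(bf)=\kappa\langle f,b\rangle+O(1/\lambda),\qquad\kappa=\frac1{2\pi}\int_0^\infty e^{is^2/2-s}\,ds .
\]
Here $\kappa\neq0$, since $|2\pi\kappa-1|<\int_0^\infty(s^2/2)e^{-s}\,ds=1$.

The function $y(\zeta)=(I-\zeta\mathcal T_1)^{-1}b=b+O(\epsilon)$ is holomorphic for $|\zeta|<\epsilon$. By \eqref{Fzeta},
\[
\big(1-\zeta\Lambda\langle y(\zeta),b\rangle\big)F(\zeta)=\zeta\,\Ev_i(b\,y(\zeta))
\]
near $0$, and hence for $|\zeta|<\epsilon$. By Rouch\'e's theorem, the first factor on the left has a zero with $0<|\zeta|<3\epsilon/4$. The right side is $\zeta(\kappa+O(\epsilon))$ and does not vanish there. This contradiction shows that $T_+(\zeta\varphi)\leq\lambda^2/2\leq e^{8\pi/\epsilon}$ for some $|\zeta|\leq\epsilon$.

Suppose that $\|q(t)\|_2$ stayed bounded as $t\to T_+$. Then $P_0(|D|q-q^2)$ would be bounded in $L^\infty$, so $[q(t)]$ would be bounded by \eqref{duh} and \eqref{highprim}. Theorem \ref{main} (a) would extend the solution past $T_+$, which is impossible.
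\end{proof}

The second example shows that the norm \eqref{Zdef} is forced. Let $\|\cdot\|_\e$ be a norm on finitely supported sequences such that $|a|\leq|a'|$ implies $\|a\|_\e\leq\|a'\|_\e$. We extend it to all sequences by taking the supremum over truncations, and we let $\|\phi\|_{(\e)}=\|(2^{-k/2}\|P_k\phi\|_2)_k\|_\e$.

\begin{proposition}\label{lattice}
Assume that there are $r,T,K>0$ such that
\[
T_+(\phi)>T\quad\text{and}\quad\|S(\phi)(T)\|_{(\e)}\leq K
\]
whenever $\widehat\phi\in C_c^\infty(\{|\xi|>1\})$ and $\|\phi\|_{(\e)}\leq r$. Then $\|a\|_\z\leq C\|a\|_\e$ for all $a$.
\end{proposition}

\begin{proof}
Each single coordinate is controlled by $\|a\|_\e$. So it suffices to consider nonnegative, finitely supported sequences which vanish for $k<k_0$, with $k_0$ large and fixed. Fix $\vartheta\in C_c^\infty((4/5,5/4))$ with $\vartheta\geq0$ and $\vartheta=1$ on $[1,6/5]$. Constants may depend on $r,T,K$, and $\e$.

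We first prove the $\ell^1$ bound, by producing a zero of the Cole--Hopf transform (compare \cite{PoSv} for the complex Burgers equation). Assume that $\sum a_k=1$. Let $\widehat\psi$ be the multiple of $\vartheta$ for which $\psi(0)=1$, and let
\[
F=\sum_ka_ke^{-iTD^2}[\psi(2^k\cdot)],\qquad\phi=F',\qquad f_\zeta(t)=1+e^{itD^2}\big(e^{-i\zeta F}-1\big).
\]
Then $\|\phi\|_{(\e)}=C\|a\|_\e$ and $\|F\|_{B^{1/2}_{2,1}}\leq C$. The dispersive estimate gives $\|F\|_\infty\leq C2^{-k_0}$. We have $\|\widehat g\|_1\leq C\|g\|_{B^{1/2}_{2,1}}$ and, by the usual product estimate, $\|F^n\|_{B^{1/2}_{2,1}}\leq C^n\|F\|_\infty^{n-1}\|F\|_{B^{1/2}_{2,1}}$. Hence
\[
f_\zeta(T,0)=1-i\zeta+O(2^{-k_0}),\qquad|\zeta|\leq2 .
\]
By Rouch\'e's theorem, $f_{\zeta_0}(T,0)=0$ for some $|\zeta_0|<2$.

For small $\zeta$, a geometric series shows that $q=i\partial_xf_\zeta/f_\zeta$ belongs to $C(\R:H^\infty_+)$. It satisfies $q(0)=\zeta\phi$ and $q_t=\partial_x(\partial_x^2f_\zeta/f_\zeta)=\partial_x(Dq-q^2)$. So $q=S(\zeta\phi)$. Suppose that $2\|\phi\|_{(\e)}\leq r$. By Theorem \ref{main} (c), the identity $i\partial_xf_\zeta(T)=S(\zeta\phi)(T)f_\zeta(T)$ then extends to all $|\zeta|<2$. At $\zeta_0$, this linear differential equation forces $f_{\zeta_0}(T)\equiv0$. This is impossible, because $f_{\zeta_0}(T)-1\in L^2$. Thus $2\|\phi\|_{(\e)}>r$, which proves that
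\begin{equation}\label{l1}
\|a\|_{\ell^1}\leq C\|a\|_\e\quad\text{for all }a.
\end{equation}

Now let $Q_2(\phi)$ be the coefficient of $\zeta^2$ in $S(\zeta\phi)(T)$. Cauchy's estimate, the hypothesis, and \eqref{l1} give
\begin{equation}\label{Q2}
\sum_j2^{-j/2}\|P_jQ_2(\phi)\|_2\leq C\|\phi\|_{(\e)}^2 .
\end{equation}
Take $\widehat\phi(\xi)=\sum_ka_k\vartheta(|\xi|/2^k)$ and $w=Q_2(\phi)-Q_2(\Pi\phi)$. By Duhamel's formula, for $\xi>0$,
\[
e^{-iT\xi^2}\widehat w(\xi)=\frac1{2\pi}\int_0^\infty\frac{1-e^{2iT\xi s}}s\,\widehat\phi(\xi+s)\widehat\phi(-s)\,ds .
\]
The integrand has nonnegative real part. Let $2^j\leq\xi\leq(5/4)2^j$, $j\geq1$. We keep only the intervals $2^k\leq s\leq(11/10)2^k$ with $k\geq j+4$. Since $k_0$ is large, this gives $|\widehat w(\xi)|\geq C^{-1}\sum_{k\geq j+4}a_k^2$. Summing over $j$ and using \eqref{Q2}, we obtain $\sum_k(k-4)a_k^2\leq C\|a\|_\e^2$.
\end{proof}

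The last example shows that the condition on $\im\phi$ cannot be weakened. Its converse follows from Theorem \ref{main} and \eqref{highprim}. The mechanism is the amplification of wave packets, as in \cite{Mi}.

\begin{proposition}\label{mizo}
Let $\sigma>0$ and $\phi\in H^\sigma$. Assume that there are $r,T,K>0$ with the following property: whenever $\widehat h\in C_c^\infty(\{|\xi|>1\})$ and $\|h\|_{H^\sigma}\leq r$, the equation has a distributional solution with initial value $\phi+h$ and norm at most $K$ in $C([-T,T]:H^\sigma)$. Then $[\im\phi]<\infty$.
\end{proposition}

\begin{proof}
Let $\widehat{v_0}\in C_c^\infty(\R)$ with $\|v_0\|_2=r/2$. For large $n$, let $q_n$ be a solution as in the hypothesis, with $h=n^{-\sigma}e^{inx}v_0$. For $y$ in a bounded interval define
\begin{align*}
v_n(y)&=n^\sigma e^{-in(x+y/2)}\,\mathbf 1_{[n/2,3n/2]}(D)\,q_n(y/(2n)),\\
p_n(y)&=\mathbf 1_{[-n/4,n/4]}(D)\,q_n(y/(2n)).
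\end{align*}
Then $\|v_n(y)\|_2\leq2^\sigma K$ and $v_n(0)\to v_0$ in $L^2$. The functions $q_n$ are bounded in $H^\sigma$, and $\partial_tq_n$ is bounded in $H^{-2}$. So $p_n(y)\to\phi$ in $L^2$, uniformly in $y$. The square of $q_n(y/(2n))-p_n(y)$ is $O(n^{-2\sigma})$ in $L^1$. Therefore \eqref{q} gives, for $\xi$ in a bounded set and $n$ large,
\[
\partial_y\widehat{v_n}=i\Big(\xi+\frac{\xi^2}{2n}\Big)\widehat{v_n}-i\Big(1+\frac\xi n\Big)\widehat{p_nv_n}+O(n^{-\sigma}).
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $v_n(y)$ converges weakly in $L^2$ for every $y$. The limit $v$ satisfies $\|v(y)\|_2\leq2^\sigma K$, $v(0)=v_0$, and $\partial_yv=\partial_xv-i\phi v$. Thus $\exp(-i\int_0^x\phi)\,v$ is a function of $x+y$, and
\[
|v(y,x)|=\exp\Big(\int_x^{x+y}\im\phi\Big)|v_0(x+y)| .
\]
The functions $v_0$ are dense in the sphere of radius $r/2$ in $L^2$. It follows that $\exp(\int_x^{x+y}\im\phi)\leq2^{\sigma+1}K/r$ for all $x,y\in\R$.
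\end{proof}

\end{document}
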